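\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\actson}{\curvearrowright}
\newcommand{\actfwm}{A^\star_{\rm wm}}
\newcommand{\Emax}{E_{\max}}
\newcommand{\ot}{\mathbin{\bar\otimes}}

\title[Maximal complexity of p.m.p. actions]{Conjugacy, orbit equivalence and von Neumann equivalence have maximal complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every countably infinite group $\Gamma$, conjugacy of the free weakly mixing probability measure preserving actions of $\Gamma$ is Borel bireducible with the universal orbit equivalence relation of Polish group actions. If $\Gamma$ is non-amenable, then the same holds for orbit equivalence and von Neumann equivalence. In particular these relations are complete analytic, as conjectured by Epstein and T\"ornquist. The case $\Gamma=\Z$ proves a conjecture of Sabok. Isomorphism of separably acting factors of each of the types ${\rm II}_1$, ${\rm II}_\infty$ and ${\rm III}_\lambda$ has the same complexity.
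\end{abstract}

\maketitle

\section{Introduction}

The isomorphism problem of ergodic theory asks when two probability measure preserving (p.m.p.) actions of a countable group $\Gamma$ are conjugate. For free ergodic actions one may also ask when they are \emph{orbit equivalent}, meaning that their orbit equivalence relations are isomorphic, or \emph{von Neumann equivalent}, meaning that their group measure space factors are isomorphic. Descriptive set theory measures the difficulty of these problems in two ways. The first treats each relation as a set of pairs.

\begin{problem}[Kechris {\cite[18.(IVb)]{kechris10}}]\label{pr.kechris}
Are these relations Borel? If not, are they complete analytic?
\end{problem}

For $\Gamma=\Z$, Hjorth \cite{hjorth01} showed that conjugacy of arbitrary actions is not Borel, and Foreman, Rudolph and Weiss \cite{frw} showed that conjugacy of ergodic actions is complete analytic. Foreman and Weiss \cite{fw25} extended this to indicable groups, and T\"ornquist \cite{tornquist11} treated groups with the relative property (T). For groups with a non-abelian free normal subgroup, Epstein and T\"ornquist \cite{et} proved that conjugacy of free weakly mixing actions is complete analytic and that the other two relations are not Borel. They conjectured that all three relations are complete analytic for every non-amenable group. The closest result to this conjecture that we know of is due to Gardella and Lupini \cite{gl}: for every non-amenable group, none of the three relations is Borel.

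The second, finer, measure is Borel reducibility. Among the orbit equivalence relations of Borel actions of Polish groups there is one, $\Emax$, to which all others reduce. We call an equivalence relation \emph{maximal} if it is Borel bireducible with $\Emax$. (The terms ``universal'' and ``complete'' orbit equivalence relation are also in use.) All three of our relations reduce to $\Emax$. In the other direction, graph isomorphism reduces to conjugacy of transformations (see \cite{foreman}), and classification by countable structures is ruled out in \cite{fw04,ikt}. Sabok conjectured that conjugacy of measure preserving transformations is maximal, see \cite[\S4.1]{open}. We determine the exact complexity for all infinite groups.

\begin{theorem}\label{t.intro1}
Let $\Gamma$ be a countably infinite group. Then conjugacy of free weakly mixing p.m.p. actions of $\Gamma$ is maximal, and in particular complete analytic. If $\Gamma$ is amenable, then already conjugacy of free mixing actions is maximal.
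\end{theorem}

\begin{theorem}\label{t.intro2}
Let $\Gamma$ be a countable non-amenable group. Then orbit equivalence and von Neumann equivalence of free weakly mixing p.m.p. actions of $\Gamma$ are maximal, and in particular complete analytic.
\end{theorem}

For an infinite amenable group the two relations in Theorem \ref{t.intro2} have a single class \cite{ow}. So these theorems settle Problem \ref{pr.kechris} for all infinite groups, and they prove both conjectures.

Isomorphism of ${\rm II}_1$ factors was shown to be complete analytic in \cite{st}, and isomorphism of factors of types ${\rm II}_\infty$ and ${\rm III}_\lambda$ was shown not to be Borel in \cite{et}. Our construction gives the following.

\begin{theorem}\label{t.intro3}
For each of the types ${\rm II}_1$, ${\rm II}_\infty$ and ${\rm III}_\lambda$, $0\leq\lambda\leq1$, isomorphism of separably acting factors of that type is maximal.
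\end{theorem}

These results require that some action of the unitary group $U(\ell^2)$ induce a maximal relation. This is itself listed as open in \cite[\S4.1]{open}; a different non-universal Polish group with this property was recently found in \cite{dlp}. We prove it first. The argument also answers a question of Kechris, which was settled for abelian groups by Gao and Pestov \cite{gp}.

\begin{theorem}\label{t.intro4}
Some Borel action of $U(\ell^2)$ induces a maximal equivalence relation. Every Polish group is a topological quotient of a closed subgroup of $U(\ell^2)$.
\end{theorem}

For non-amenable groups we start, as do \cite{ioana11,epstein,et,gl}, from an action co-induced from a rigid action of a free group. In those papers a separability argument determines the action of the free group up to countably many possibilities. We determine it exactly, by studying how a rigid factor reacts when the coordinates of a product space are resampled.

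The paper is organized as follows. In \S2 we collect background and state the three results from which Theorems \ref{t.intro1}--\ref{t.intro3} follow. Theorem \ref{t.intro4} is proved in \S3. In \S4 we reduce $\Emax$ to conjugacy for one particular amenable group, and in \S5 we pass to all infinite amenable groups. The resampling lemmas are proved in \S6 and applied to non-amenable groups in \S7. The proofs are completed in \S8.

\section{Preliminaries and statement of results}

\subsection{Global theory}
Probability spaces are standard, and null sets are ignored. We write $(Y,\nu)$ for $[0,1]$ with Lebesgue measure, and give $\Aut(Y,\nu)$ the weak topology. For a countable group $\Gamma$, let $A(\Gamma)$ be the Polish space of homomorphisms $\Gamma\to\Aut(Y,\nu)$, and let $\actfwm(\Gamma)$ be the subspace of free weakly mixing actions, see \cite{kechris10}. Actions on any other fixed non-atomic space are regarded as elements of $A(\Gamma)$ through a fixed isomorphism with $Y$.

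Two free ergodic actions are \emph{stably orbit equivalent} if their orbit equivalence relations have isomorphic restrictions to non-null sets. They are \emph{stably von Neumann equivalent} if their factors have isomorphic non-zero corners. Conjugacy implies orbit equivalence, which implies von Neumann equivalence, which implies stable von Neumann equivalence.

\subsection{Borel reducibility}
We write $E\leq_BE'$ if there is a Borel map $f$ with $xEy\iff f(x)E'f(y)$. For a Polish space $P$, let $\mathcal F(P)$ be the Effros Borel space of its closed subsets. We use three known facts.
\begin{enumerate}[(B1)]
\item Linear isometry of separable real Banach spaces, coded as closed subspaces of a universal space, is maximal (Melleray \cite{melleray}).
\item If $G_0$ is a closed subgroup of a Polish group $G$, then the orbit relation of any Borel action of $G_0$ reduces to that of the left translation action of $G$ on $\mathcal F(G)^\N$ \cite[2.6.1 and 3.5.2]{bk}.
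\item Isomorphism of separably acting factors, and orbit equivalence of free ergodic actions of a countable group, reduce to $\Emax$. The group measure space construction and tensoring with a fixed factor are Borel maps (Sasyk and T\"ornquist \cite{st}).
\end{enumerate}

Call a sequence in a separable metric space $K$ \emph{rich} if every point of $K$ is the limit of a subsequence. By the Kuratowski--Ryll-Nardzewski theorem, a rich sequence in a non-empty $K\in\mathcal F(P)$ can be chosen as a Borel function of $K$. The next observation is familiar from the Weyl--von Neumann theorem.

\begin{lemma}\label{l.match}
If $(v_n)$ and $(w_n)$ are rich in $(K,d)$, then there is a permutation $\tau$ of $\N$ with $\sum_nd(v_{\tau(n)},w_n)^{1/2}<\infty$.
\end{lemma}

\begin{proof}
Go back and forth. At step $k$, match the first unused term of one sequence with an unused term of the other at distance less than $4^{-k}$.
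\end{proof}

\subsection{Rigid actions}
An inclusion $Q\subseteq M$ of tracial von Neumann algebras is \emph{rigid} \cite[\S4]{popa06a} if normal, subunital, subtracial completely positive maps on $M$ which converge to the identity pointwise in $\|\cdot\|_2$ do so uniformly on the unit ball of $Q$. The inclusion remains rigid if $M$ is enlarged. An action $F\actson(B,\mu_B)$ is \emph{rigid} if $L^\infty(B)\subseteq L^\infty(B)\rtimes F$ is rigid.

A \emph{coupling} on a probability space $V$ is a measure on $V\times V$ with both marginals equal to the given measure. Couplings $\lambda_t$ \emph{tend to the diagonal} if $\lambda_t(C\times(V\setminus C))\to0$ as $t\to0$, for every Borel set $C$.

\begin{theorem}[Ioana {\cite[Theorem 4.4]{ioana10}}, see {\cite[Proposition 1]{is}}]\label{t.ioana}
Let $F\actson B$ be rigid. Suppose that couplings $\nu_t$ on $B$ tend to the diagonal, and that $\|(g\times g)_*\nu_t-\nu_t\|\to0$ in total variation for all $g\in F$. Then the $\nu_t$-measure of the diagonal tends to $1$.
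\end{theorem}

\begin{theorem}[Gaboriau {\cite[Theorems 1.7 and 1.8]{gaboriau11}}]\label{t.gaboriau}
For $2\leq n<\infty$ there is a free ergodic rigid action of $\F_n$ in which the first generator acts as a Bernoulli shift, and whose orbit equivalence relation has only inner automorphisms.
\end{theorem}

\subsection{Statement of results}
The first result provides one complicated family of actions. The other two transfer it to a given group $\Gamma$.

\begin{theorem}\label{t.family}
There are a countable amenable group $H$ and a Borel map $e\mapsto\alpha_e$ from the domain of $\Emax$ to the ergodic actions in $A(H)$ such that each $\alpha_e(H)$ is closed in $\Aut(Y,\nu)$, and the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $e\mathrel{\Emax}e'$;
\item $\alpha_e$ and $\alpha_{e'}$ are conjugate actions;
\item $\alpha_e(H)$ and $\alpha_{e'}(H)$ are conjugate subgroups of $\Aut(Y,\nu)$.
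\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.amenable}
Let $\Gamma$ and $H$ be countably infinite amenable groups. There is a Borel map $\alpha\mapsto\sigma_\alpha$ from ergodic actions of $H$ to free mixing actions of $\Gamma$ which sends conjugate actions to conjugate actions and has the following property. If $\sigma_\alpha$ and $\sigma_{\alpha'}$ are conjugate, and $\alpha(H)$ and $\alpha'(H)$ are closed, then these subgroups are conjugate in $\Aut(Y,\nu)$.
\end{theorem}

\begin{theorem}\label{t.nonamenable}
Let $\Gamma$ and $H$ be countable groups, with $\Gamma$ non-amenable. There is a Borel map $A(H)\to\actfwm(\Gamma):\alpha\mapsto\sigma_\alpha$ which sends conjugate actions to conjugate actions and has the following property. If $\sigma_\alpha$ and $\sigma_{\alpha'}$ are stably von Neumann equivalent, then $\alpha$ and $\alpha'$ are conjugate.
\end{theorem}

\section{Banach spaces and the unitary group}

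Let $m$ be the product of standard Cauchy distributions on $\R^\N$. Let $G_0$ be the Polish group of non-singular automorphisms of $(\R^\N,m)$. It acts continuously and linearly on the space $L^0(m)$ of real random variables, with convergence in measure. The Koopman representation embeds $G_0$ as a closed subgroup of $U(\ell^2)$, and the Gaussian construction embeds $U(\ell^2)$ as a closed subgroup of $\Aut(Y,\nu)$; see \cite[17.46]{kechris95} and \cite[Appendix E]{kechris10}.

For $a\in\ell^1$, the series $\hat a(x)=\sum_na(n)x_n$ converges in measure and has the Cauchy distribution with scale $\|a\|_1$. Hence $a\mapsto\hat a$ is a linear homeomorphism of $\ell^1$ onto a closed subspace of $L^0(m)$.

Let $E$ be a separable real Banach space, and let $v=(v_n)$ be rich in its unit ball. Define $Q_v:\ell^1\to E$ by $Q_va=\sum_na(n)v_n$. By successive approximation, every $e\in E$ equals $Q_va$ for some $a$ with $\|a\|_1\leq2\|e\|$. Put
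$$
S_v=\{(\hat a,\|Q_va\|):a\in\ell^1\}\in\mathcal F(L^0(m)\times\R),
$$
and let $G_0$ act on the first coordinate. The next lemma is a measure-theoretic version of the theorem of Lindenstrauss and Rosenthal \cite{lr} on the uniqueness of quotient maps from $\ell^1$.

\begin{lemma}\label{l.cauchy}
Let $v$ and $w$ be rich in the unit ball of $E$. There are $g\in G_0$ and a bounded invertible operator $L$ on $\ell^1$ such that $Q_vL=Q_w$ and $\hat a\circ g=\widehat{La}$ for all $a\in\ell^1$. In particular, $S_v$ and $S_w$ lie in the same $G_0$-orbit.
\end{lemma}

\begin{proof}
The asserted relation between $v$ and $w$ is transitive, and it holds when $w$ is a rearrangement of $v$. By Lemma \ref{l.match} we may therefore assume that $\sum_n\|w_n-v_n\|^{1/2}<\infty$. Split $\N=N_0\sqcup N_1$ so that $v$ is rich along each part. Then so is $w$. Let $u$ agree with $w$ on $N_0$ and with $v$ on $N_1$. It suffices to treat the pair $v,u$, since the pair $u,w$ is treated in the same way with $N_0$ and $N_1$ exchanged.

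For $n\in N_0$ choose $a_n\in\ell^1(N_1)$ with $Q_va_n=w_n-v_n$ and $\|a_n\|_1\leq2\|w_n-v_n\|$. Put
$$
La=a+\sum_{n\in N_0}a(n)a_n.
$$
Then $L$ is bounded, $(L-1)^2=0$, and $Q_vL=Q_u$. Define $g(x)_n=x_n+\hat a_n(x)$ for $n\in N_0$, and $g(x)_n=x_n$ for $n\in N_1$.

For fixed $x|_{N_1}$, the map $g$ is the translation of $\R^{N_0}$ by $(\hat a_n(x))_{n\in N_0}$. The expectation of $|\hat a_n|^{1/2}$ is a constant multiple of $\|a_n\|_1^{1/2}$, which is summable. So the translation vector lies in $\ell^2$ almost surely. The Hellinger distance between the Cauchy distribution and its translate by $h$ is $O(|h|)$, because the square root of the density has a square integrable derivative. By Kakutani's theorem \cite{kakutani}, translations by vectors in $\ell^2$ preserve the class of the product measure. Fubini's theorem now gives $g\in G_0$. Finally, $\hat a\circ g=\widehat{La}$ holds for finitely supported $a$, and so for all $a$ by continuity.
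\end{proof}

\begin{proof}[Proof of Theorem \ref{t.intro4}]
Let $v$ and $w$ be rich in the unit balls of $E$ and $E'$. If $E$ and $E'$ are linearly isometric, then $S_v$ and $S_w$ lie in the same orbit by Lemma \ref{l.cauchy}. Conversely, an element of $G_0$ taking $S_v$ to $S_w$ induces a linear bijection $L$ of $\ell^1$ with $\|Q_wLa\|=\|Q_va\|$. This descends to a linear isometry of $E$ onto $E'$. Since $v$, and hence $S_v$, can be chosen as a Borel function of $E$, (B1) shows that a Borel action of $G_0$ induces a maximal relation. By (B2), so does an action of $U(\ell^2)$.

Taking $w=v$, we obtain a continuous homomorphism from the stabilizer of $S_v$, which is closed in $G_0$, to the linear isometry group of $E$ with the strong topology. It is onto: given an isometry $T$, apply Lemma \ref{l.cauchy} to $w=(Tv_n)$ and note that $S_w=S_v$. Every Polish group is a closed subgroup of such an isometry group. By the open mapping theorem, it is a quotient of its preimage in $G_0$.
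\end{proof}

We need this result in another form. Let $L^0(Y,\Z)$ be the Polish space of measurable maps $Y\to\Z$, with the metric $d(f,f')=\nu(f\neq f')$.

\begin{corollary}\label{c.closed}
The action of $\Aut(Y,\nu)$ on the non-empty closed subsets of $L^0(Y,\Z)$ induces a maximal relation.
\end{corollary}

\begin{proof}
Let $G=\Aut(Y,\nu)$. By Theorem \ref{t.intro4} and (B2), the action of $G$ on $\mathcal F(G)^\N$ induces a maximal relation. For $j,k\in\N$, choose $p_{j,k}:Y\to\Z\setminus\{0\}$ whose level sets are the dyadic intervals of length $2^{-k}$, so that the ranges of these maps are pairwise disjoint. Send $(C_j)\in\mathcal F(G)^\N$ to the closure $K$ of
$$
\{0\}\cup\{p_{j,k}\circ g^{-1}:j,k\in\N,\ g\in C_j\}.
$$
This map is Borel and equivariant. It is injective, since $g\in C_j$ if and only if $p_{j,k}\circ g^{-1}\in K$ for all $k$.
\end{proof}

\section{A family of actions of an amenable group}

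In this section we prove Theorem \ref{t.family}. Throughout, $f=(f_n)$ and $f'=(f'_n)$ are rich sequences in closed sets $K,K'\subseteq L^0(Y,\Z)$.

\begin{lemma}\label{l.tail}
The sets $K$ and $K'$ lie in the same orbit if and only if there are $\varphi\in\Aut(Y,\nu)$ and a permutation $\tau$ of $\N$ such that for almost every $y$,
\begin{equation}\label{eq.tail}
f'_n(\varphi y)=f_{\tau(n)}(y)\quad\text{for all but finitely many }n.
\end{equation}
\end{lemma}

\begin{proof}
If $K'\circ\varphi=K$, use Lemma \ref{l.match} and the Borel--Cantelli lemma. Conversely, \eqref{eq.tail} gives $d(f'_n\circ\varphi,f_{\tau(n)})\to0$. Hence $(f'_n\circ\varphi)$ and $(f_n)$ have the same subsequential limits.
\end{proof}

\subsection{A transformation}
We record the data in \eqref{eq.tail} in the ergodic components of a non-ergodic transformation. Coding by non-ergodic transformations goes back to Hjorth \cite{hjorth01}.

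Let $\T=\R/\Z$, $\Sigma=\bigoplus_\N\Z$, $\Xi=[0,1]^\N$ and $P=[0,1]^\Sigma\times\T^{\Sigma\times\N}$, the last two with product measure. Since $\T$ contains a perfect set which is linearly independent over $\Z$, there is a Borel injection $\iota:[0,1]\times[0,1]\times\Z\to\T$ with linearly independent range. For $u\in\Z^\N$ and $\xi\in\Xi$, define $T_{u,\xi}:P\to P$ by
$$
T_{u,\xi}(\eta,t)=\big(\eta,\ (t_{s,n}+\iota(\xi_n,\eta_s,u_n+s_n))_{s\in\Sigma,\,n\in\N}\big).
$$
Write $f(y)=(f_n(y))_n$, and define $T_f(y,\xi,p)=(y,\xi,T_{f(y),\xi}\,p)$ on $Y\times\Xi\times P$.

\begin{lemma}\label{l.code}
{\rm(i)} If $K$ and $K'$ lie in the same orbit, then $T_f$ is conjugate to $T_{f'}$ by a map $(y,\xi,p)\mapsto(\varphi y,\psi\xi,\chi_yp)$, where $\varphi$, $\psi$ and all $\chi_y$ are measure preserving automorphisms.

{\rm(ii)} Suppose $T_f$ is conjugate to $T_{f'}$ or $T_{f'}^{-1}$ by a map which carries the $\sigma$-algebra of $Y$ onto itself and that of $\Xi$ onto itself. Then $K$ and $K'$ lie in the same orbit.
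\end{lemma}

\begin{proof}
(i) Take $\varphi$ and $\tau$ as in \eqref{eq.tail}, so that $r(y)=f'(\varphi y)-f(y)\circ\tau$ lies in $\Sigma$. Put $\psi\xi=\xi\circ\tau$. For fixed $y$, the map $s\mapsto s'=s\circ\tau-r(y)$ permutes $\Sigma$, and
$$
f'_n(\varphi y)+s'_n=f_{\tau(n)}(y)+s_{\tau(n)}.
$$
So we may take $\chi_y(\eta,t)=(\eta',t')$, where $\eta'_{s'}=\eta_s$ and $t'_{s',n}=t_{s,\tau(n)}$.

(ii) Almost surely $\xi$ and $\eta$ are injective. Then $T_f$ acts on the torus over $(y,\xi,\eta)$ as an ergodic rotation. Its group of eigenvalues is generated by the image under $\iota$ of
$$
D_f(y,\xi,\eta)=\{(\xi_n,\eta_s,f_n(y)+s_n):s\in\Sigma,\ n\in\N\}.
$$
This group is the same for the inverse rotation. It determines $D_f(y,\xi,\eta)$, since the range of $\iota$ is independent.

The conjugacy has the form $(y,\xi,\eta,t)\mapsto(\varphi y,\psi\xi,\eta',t')$, and it maps almost every ergodic component isomorphically onto an ergodic component. Thus $D_f(y,\xi,\eta)=D_{f'}(\varphi y,\psi\xi,\eta')$ almost everywhere.

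Fix a typical $\xi$. Comparing first entries gives $\psi\xi=\xi\circ\tau$ for a unique permutation $\tau$, which therefore does not depend on $y$. Comparing second entries gives $\eta'_0=\eta_s$ for some $s\in\Sigma$. The triples with this second entry then show that $f'_n(\varphi y)=f_{\tau(n)}(y)+s_{\tau(n)}$ for all $n$. As $s$ has finite support, \eqref{eq.tail} holds for almost every $y$.
\end{proof}

\subsection{Naming the two $\sigma$-algebras}
Let $A$ and $S$ be the finitary alternating and symmetric groups on $\N$, and let $H=A\times S\times\Z$. This group is amenable. Define an action $\alpha_f$ of $H$ on
$$
Y^\N\times\Xi^\N\times P^{\N\times\N}\times\{0,1\}^H,
$$
whose points we write as $((y^i),(\xi^j),(p^{ij}),\omega)$, as follows. The group $A$ permutes the indices $i$, and $S$ permutes the indices $j$. The generator of $\Z$ fixes all $y^i$ and $\xi^j$, and applies $T_{f(y^i),\xi^j}$ to $p^{ij}$. On $\omega$, the whole group $H$ acts by the uniform Bernoulli shift.

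\begin{proof}[Proof of Theorem \ref{t.family}]
The map $f\mapsto\alpha_f$ is continuous. By Corollary \ref{c.closed} it suffices to prove the theorem for this family, with (i) replaced by the statement that $K$ and $K'$ lie in the same orbit.

The translates of $\{\omega(1)=0\}$ by distinct elements of $H$ are at distance $1/2$ in the measure algebra. So $\alpha_f$ is injective, and its image is discrete and therefore closed.

Let $A'$ be the alternating subgroup of $S$, and let $A_i\leq A$ and $A'_j\leq A'$ be the stabilizers of $i$ and $j$. The group $A\times A'$ acts by permuting independent coordinates. Hence a set invariant under a subgroup of $A\times A'$ depends only on the coordinates having finite orbits under that subgroup. It follows that $\alpha_f$ is ergodic, and that the invariant $\sigma$-algebras of
$$
A_i\times A',\qquad A\times A'_j,\qquad A_i\times A'_j
$$
are generated by $y^i$, by $\xi^j$, and by $(y^i,\xi^j,p^{ij})$, respectively.

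Suppose $K$ and $K'$ lie in the same orbit, and take $\varphi,\psi,\chi$ from Lemma \ref{l.code}(i). Applying $\varphi$ to each $y^i$, $\psi$ to each $\xi^j$, and $\chi_{y^i}$ to each $p^{ij}$ conjugates $\alpha_f$ to $\alpha_{f'}$. This proves (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is trivial.

Assume (iii). Then there are a measure preserving automorphism $\theta$ and $\delta\in\Aut(H)$ with $\theta\alpha_f(h)\theta^{-1}=\alpha_{f'}(\delta h)$ for all $h$. The automorphism $\delta$ acts on the center $\Z$ by $\pm1$. The only non-abelian minimal normal subgroups of $H$ are $A$ and $A'$. They are not exchanged by $\delta$, because the quotients of $H$ by their centralizers are $A$ and $S$, and only $A$ is simple. Every automorphism of $A$ is induced by a permutation of $\N$ \cite[Theorem 8.2A]{dm}. Hence $\delta(A_1)=A_i$ and $\delta(A'_1)=A'_j$ for some $i$ and $j$.

So $\theta$ induces an isomorphism from the factor $(y^1,\xi^1,p^{11})$ to the factor $(y^i,\xi^j,p^{ij})$ which satisfies the hypothesis of Lemma \ref{l.code}(ii). This gives (i).
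\end{proof}

\section{Actions of amenable groups}

We prove Theorem \ref{t.amenable} using skew products over a base which can be recognized spectrally.

Call a unitary representation of $\Gamma$ \emph{regular} if it is contained in a multiple of the left regular representation $\lambda$, and \emph{singular} if it has no non-zero regular subrepresentation. Every representation splits uniquely into a regular and a singular part. The tensor product of a regular representation with any representation is regular. A vector $\zeta$ with $\langle\pi(\cdot)\zeta,\zeta\rangle\in\ell^2(\Gamma)$ lies in the regular part, by Godement's theorem.

\subsection{The base}
The following lemma is in the spirit of \cite{ft}.

\begin{lemma}\label{l.singular}
Every countably infinite group $\Gamma$ has a positive definite function $\phi\in\ell^4(\Gamma)$ whose GNS representation is faithful and singular.
\end{lemma}

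\begin{proof}
Let ${\rm tr}$ be the trace of the group von Neumann algebra $L\Gamma$. For $h\in L\Gamma$, put $\phi_h(\gamma)={\rm tr}(h\lambda_\gamma)$. Let $\mathcal P$ be the closure in $\ell^4(\Gamma)$ of $\{\phi_h:h\geq0,\ {\rm tr}(h)=1\}$. Its elements are states on $C^*(\Gamma)$. For $k\geq1$, let $O_k$ be the open set of $\phi\in\mathcal P$ for which there is $x\in C^*(\Gamma)$ with $0\leq x\leq1$, $\phi(x)>1-1/k$ and ${\rm tr}(x)<1/k$.

We claim that $O_k$ is dense. Fix $h\geq0$ of trace $1$, and let $\delta=1/(2k)$. As $L\Gamma$ is diffuse, it contains orthogonal projections $e_1,\dots,e_N$ of trace $1/N$. Let $p=\sum_i\epsilon_ie_i$, where the $\epsilon_i\in\{0,1\}$ are independent with mean $\delta$. Put $h'=\delta^{-1}h^{1/2}ph^{1/2}$ and $h_i=h^{1/2}e_ih^{1/2}$. Then
$$
h'-h=\sum_i(\epsilon_i/\delta-1)h_i,\qquad\|\phi_{h_i}\|_\infty\leq\frac{\|h\|}N,\qquad\|\phi_{h_i}\|_2^2\leq\frac{\|h\|^2}N.
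$$
Expanding the fourth moment gives
$$
\E\|\phi_{h'}-\phi_h\|_4^4\leq C_\delta\sum_\gamma\Big(\sum_i|\phi_{h_i}(\gamma)|^2\Big)^2\leq C_\delta\frac{\|h\|^4}N.
$$
So for large $N$ there is an outcome with ${\rm tr}(p)<1/k$ and $\phi_{h'}/\phi_{h'}(1)$ as close to $\phi_h$ as we like. The support projection of $h'$ has trace at most ${\rm tr}(p)$. By Kaplansky's density theorem, $\phi_{h'}/\phi_{h'}(1)\in O_k$. This proves the claim.

Choose $\phi\in\bigcap_kO_k$ with $\|\phi-\phi_1\|_4<1$, and let $x_k$ witness that $\phi\in O_k$. Since $|\phi(\gamma)|<1$ for $\gamma\neq1$, the GNS representation is faithful. The regular part of its cyclic vector defines a positive functional $\phi'\leq\phi$ which is normal on $L\Gamma$. Then $\phi'(x_k)\to0$ and $\phi'(1-x_k)\to0$, so $\phi'=0$. Hence the representation is singular.
\end{proof}

Let $\pi$ be this representation, and let $\Gamma\actson X_0$ be the Gaussian action of the underlying real representation. It is free and mixing. Its first chaos is $\pi\oplus\bar\pi$, which is singular. All higher chaoses are regular, since a product of two $\ell^4$ coefficients lies in $\ell^2$. Thus, in any finite or countable power of $X_0$, the singular part of $L^2$ is spanned by the constants and the first chaoses of the individual coordinates. In particular, it generates the whole $\sigma$-algebra. We put $X=X_0^\N$.

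\subsection{The cocycle}
Now let $\Gamma$ and $H=\{h_1,h_2,\dots\}$ be amenable, with $h_1=1$. Recursively choose finite sets $\Phi_n\subseteq H$ containing $1$ such that
\begin{equation}\label{eq.folner}
|\Phi_ns\triangle\Phi_n|\leq2^{-n}|\Phi_n|\quad\text{for all }s\in\Phi_{n-1}\cdots\Phi_1\{h_1,\dots,h_n\}.
\end{equation}
Choose finite sets $K_n$ increasing to $\Gamma$ with $|K_n|\geq n|\Phi_n\cdots\Phi_1|$. By \cite{ow}, the orbit relation on $X_0$ is an increasing union of finite equivalence relations, and the quotients by these are non-atomic. So there are uniformly distributed maps $g_n:X_0\to\Phi_n$ such that, with probability at least $1-2^{-n}$, we have $g_n(\gamma x)=g_n(x)$ for all $\gamma\in K_n$.

For $x=(x_n)\in X$ put
$$
G_n(x)=g_n(x_n)\cdots g_1(x_1),\qquad c(\gamma,x)=\lim_nG_n(\gamma x)^{-1}G_n(x).
$$
The sequence is almost surely eventually constant, and $c:\Gamma\times X\to H$ is a cocycle. Let $c_n$ be the cocycle defined in the same way from $g_{n+1},g_{n+2},\dots$. Then
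\begin{equation}\label{eq.cn}
c(\gamma,x)=G_n(\gamma x)^{-1}c_n(\gamma,x_{>n})G_n(x).
\end{equation}
The next lemma is an analogue of a theorem of Helson and Parry \cite{hp}.

\begin{lemma}\label{l.regular}
Let $\rho$ be a unitary representation of $H$ on $\mathcal K$ without non-zero invariant vectors. Then the representation of $\Gamma$ on $L^2(X;\mathcal K)$ given by $(\gamma\xi)(\gamma x)=\rho(c(\gamma,x))\xi(x)$ is regular.
\end{lemma}

\begin{proof}
It suffices to show that $\xi(x)=u(x)\zeta$ has no singular part, where $\zeta\in\mathcal K$ and $u$ is a function of $x_1,\dots,x_k$ with $|u|\leq1$.

By \eqref{eq.cn}, multiplication by $\rho(G_n(x))$ turns our representation into the tensor product of $L^2(X_0^n)$ with another representation. It sends $\xi$ to $\xi_n=u\,\rho(G_n)\zeta$, which depends only on $x_1,\dots,x_n$. The singular part of $L^2(X_0^n)$ lies in the orthogonal sum of the functions of $x_{<n}$ and the mean zero functions of $x_n$. Hence the singular part of $\xi$ has norm at most
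$$
\|\E(\xi_n\mid x_{<n})\|+\|\E(\xi_n\mid x_n)\|.
$$
Let $R_n=|\Phi_n|^{-1}\sum_{g\in\Phi_n}\rho(g)$, and let $n>k+1$. We have $\E(\xi_n\mid x_{<n})=uR_n\rho(G_{n-1})\zeta$. By \eqref{eq.folner} its norm is at most $\varepsilon_n=\|R_n\zeta\|+2^{-n}\|\zeta\|$, and $\varepsilon_n\to0$ by the mean ergodic theorem. The second term equals $\|\E\xi_{n-1}\|$, which is at most $\varepsilon_{n-1}$.
\end{proof}

\begin{lemma}\label{l.ergodic}
The action $\gamma(x,h)=(\gamma x,c(\gamma,x)h)$ of $\Gamma$ on $X\times H$ is ergodic.
\end{lemma}

\begin{proof}
Fix $n$, write $x'=x_{>n}$, and let $N(x')=\{\gamma:c_n(\gamma,x')=1\}$. We first show that $N(x')$ is almost surely infinite. Let $l>n$. With probability at least $1-2^{-l}$, the function $c_n(\cdot,x')$ takes at most $|\Phi_l\cdots\Phi_1|$ values on $K_l$. If it agrees at $\gamma$ and $\gamma'$, then $\gamma'\gamma^{-1}\in N(\gamma x')$. So on this event $\sum_{\gamma\in K_l}|N(\gamma x')|^{-1}\leq|\Phi_l\cdots\Phi_1|$. Integrating gives $\E(|N|^{-1})\leq1/l+2^{-l}$, and we let $l\to\infty$.

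Let $\Psi$ be an invariant function on $X\times H$ with $|\Psi|\leq1$. Put $\Psi_n(x,h)=\Psi(x,G_n(x)^{-1}h)$. For fixed $h$, let $w(x')\in L^2(X_0^n)$ be the function $\Psi_n(\cdot,x',h)$ minus its mean. By \eqref{eq.cn}, $w(\gamma x')=\gamma w(x')$ for $\gamma\in N(x')$. The sets $N(x')x'$ are the classes of an aperiodic p.m.p. equivalence relation. By Poincar\'e recurrence, for almost every $x'$ and every $\varepsilon>0$ there are infinitely many $\gamma$ with $\|\gamma w(x')-w(x')\|<\varepsilon$. As $X_0^n$ is mixing, $w=0$.

So $\Psi_n$ does not depend on $x_1,\dots,x_n$. With $\psi_n(h)=\E\Psi_n(\cdot,h)$, we get
$$
\E(\Psi(\cdot,h)\mid x_{<n})=|\Phi_n|^{-1}\sum_{g\in\Phi_n}\psi_n(gG_{n-1}(x)h).
$$
For $h\in\{h_1,\dots,h_n\}$, \eqref{eq.folner} shows that this is within $2^{-n}$ of a number depending on neither $x$ nor $h$. By martingale convergence, $\Psi$ is constant.
\end{proof}

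\begin{proof}[Proof of Theorem \ref{t.amenable}]
Let $\sigma_\alpha$ be the action $\gamma(x,y)=(\gamma x,\alpha(c(\gamma,x))y)$ on $X\times Y$. It is free, it depends continuously on $\alpha$, and conjugate actions $\alpha$ give conjugate actions $\sigma_\alpha$. If $\alpha$ is ergodic, then $L^2(X\times Y)\ominus L^2(X)$ is regular by Lemma \ref{l.regular}. So $\sigma_\alpha$ is mixing, and the singular part of its Koopman representation generates exactly the $\sigma$-algebra of $X$.

A conjugacy from $\sigma_\alpha$ to $\sigma_{\alpha'}$ therefore has the form $(x,y)\mapsto(Ox,\theta_xy)$, where $O$ commutes with $\Gamma$, $\theta_x\in\Aut(Y,\nu)$, and
$$
\theta_{\gamma x}\,\alpha(c(\gamma,x))=\alpha'(c(\gamma,Ox))\,\theta_x.
$$
Thus $(x,h)\mapsto\alpha'(H)\theta_x\alpha(h)$ is an invariant map from $X\times H$ to the coset space $\alpha'(H)\backslash\Aut(Y,\nu)$. This space is standard because $\alpha'(H)$ is closed, so the map is constant by Lemma \ref{l.ergodic}. Hence $\theta_x\alpha(H)\theta_x^{-1}\subseteq\alpha'(H)$ for almost every $x$. The inverse conjugacy gives the opposite inclusion for almost every $x$.
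\end{proof}

\section{Rigid factors and resampling}

In this section we show that a rigid factor of a product space locally depends on only finitely many coordinates. The underlying idea, to play rigidity against a deformation of a Bernoulli action, is due to Popa \cite{popa06b}. Resampling corresponds to Ioana's tensor length deformation \cite{ioana07}.

\subsection{Piecewise functions}
Let $q$ and $\pi$ be Borel maps from a probability space to standard Borel spaces. We say that $q$ is \emph{piecewise a function of} $\pi$ on a set $C$ if $C$ is a countable union of Borel sets on each of which $q=f\circ\pi$ for some Borel map $f$.

There is a largest such set $D(q|\pi)$. It consists of the points $z$ for which $q(z)$ is an atom of the conditional distribution of $q$ given $\pi(z)$. Indeed, if $q=f\circ\pi$ on $C$, then almost every point of $C$ has this property. Conversely, the atoms can be enumerated by Borel functions of $\pi(z)$, by the Lusin--Novikov theorem.

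If $\pi_1$ and $\pi_2$ are conditionally independent given $\pi$, then
\begin{equation}\label{eq.meet}
D(q|\pi,\pi_1)\cap D(q|\pi,\pi_2)=D(q|\pi).
\end{equation}
To see this, suppose $q=f_1(\pi,\pi_1)=f_2(\pi,\pi_2)$ on $C$. Independent random variables almost surely agree only at atoms of their distributions. So on $C$, the value of $q$ is an atom of the distribution of $f_1(\pi,\pi_1)$ given $\pi$, and these atoms can again be enumerated.

Now consider a product probability space $V\times\prod_{i\in I}W_i$, with $I$ countable, and a Borel map $q$ on it. For $K\subseteq I$, let $D_K=D(q|\pi_K)$, where $\pi_K$ forgets the coordinates in $K$. By \eqref{eq.meet}, $D_{K\cup L}=D_K\cap D_L$. Define the set of \emph{essential coordinates} at $z$ by
$$
J(z)=\{i\in I:z\notin D_{\{i\}}\}.
$$
A coordinate with $W_i$ finite is never essential. Let $z^t$ be obtained from $z$ by resampling each coordinate in $I$ independently with probability $t$.

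\begin{lemma}\label{l.junta}
Suppose the probability that $q(z^t)=q(z)$ tends to $1$ as $t\to0$. Then $J(z)$ is almost surely finite. For each finite $J_0\subseteq I$, on the set $\{J=J_0\}$ the map $q$ is piecewise a function of the $V$-coordinate and the coordinates in $J_0$.
\end{lemma}

\begin{proof}
The description by atoms gives versions of the sets $D_K$ which are jointly Borel in $z$ and $K$. Let $K$ contain each $i\in I$ independently with probability $t$, and let $h_t(z)$ be the probability that $z\in D_K$. If $z\notin D_K$, then resampling the coordinates in $K$ almost surely changes $q$. Hence $\int h_t\to1$. Also, $z\in D_K$ almost surely implies $K\cap J(z)=\emptyset$. So $h_t\leq(1-t)^{|J|}$, and $J$ is almost surely finite.

Fix $J_0$ and $t=1/l$. For finite $L\subseteq I\setminus J_0$, the sets $D_{K\cup L}$ and $D_K$ agree on $\{J=J_0\}$. By Fubini's theorem and Kolmogorov's zero-one law, for almost every $z\in\{J=J_0\}$ the event $z\in D_{K\setminus J_0}$ has probability $0$ or $1$. It has probability $1$ if $h_t(z)>0$.

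Colour the elements of $I\setminus J_0$ independently and uniformly with $l$ colours. Each of the colour classes $K_1,\dots,K_l$ is distributed as $K\setminus J_0$. So for a typical colouring,
$$
\{J=J_0\}\cap\{h_{1/l}>0\}\subseteq D_{K_1}\cap\dots\cap D_{K_l}=D_{I\setminus J_0}.
$$
Now let $l\to\infty$.
\end{proof}

\subsection{Stability of rigid factors}

\begin{lemma}\label{l.stable}
Let $G\actson V$ be a p.m.p. action of a countable group, and let $\lambda_t$ be $G$-invariant couplings on $V$ tending to the diagonal. Let $\Omega$ be a probability space, let $v:V\times\Omega\to V$ be the projection, and let $T\subseteq V\times\Omega$ be non-null. Suppose that:
\begin{enumerate}[\rm(a)]
\item a countable group $F$ acts on $T$, preserving the normalized measure, and $v(g\cdot z)\in Gv(z)$ for all $g\in F$ and $z\in T$;
\item $q:T\to B$ is a factor map onto a rigid action of $F$;
\item $q$ is piecewise a function of $v$.
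\end{enumerate}
Extend $q$ by a constant outside $T$. Let $z=(v_1,\omega)$ and $z'=(v_2,\omega)$, where $(v_1,v_2)$ has distribution $\lambda_t$ and $\omega\in\Omega$ is independent of it. Then the probability that $q(z)=q(z')$ tends to $1$.
\end{lemma}

\begin{proof}
Approximation by rectangles shows that the distribution of $(z,z')$ tends to the diagonal. So for any fixed countable partition, $z$ and $z'$ lie in the same piece with probability tending to $1$. Let $\nu_t$ be the distribution of $(q(z),q(z'))$ restricted to the event $z,z'\in T$. For $C\subseteq T$, let $h_C(v_1)$ be the measure of the section of $C$ over $v_1$, and let $h_C\lambda_t$ be the measure with density $h_C(v_1)$.

Fix $g\in F$. Partition $T$ into sets $C_k$ on which $q=f_k\circ v$ and $v(g\cdot z)=\gamma_kv(z)$, with $f_k$ Borel and $\gamma_k\in G$. On $g\cdot C_k$ we have $q=f'_k\circ v$, where $f'_k=g\circ f_k\circ\gamma_k^{-1}$. Since $g$ and $\gamma_k$ preserve measure, $h_{g\cdot C_k}=h_{C_k}\circ\gamma_k^{-1}$. Using the partitions $(C_k)$ and $(g\cdot C_k)$, we see that each of
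$$
\sum_k(f_k\times f_k)_*(h_{C_k}\lambda_t)\quad\text{and}\quad\sum_k(f'_k\times f'_k)_*(h_{g\cdot C_k}\lambda_t)
$$
differs from $\nu_t$ by $o(1)$ in total variation. As $\lambda_t$ is $G$-invariant, the second sum is the image of the first under $g\times g$. Thus $\|(g\times g)_*\nu_t-\nu_t\|\to0$.

After division by the measure of $T$, the marginals of $\nu_t$ are at most $\mu_B$ and its mass tends to $1$. Adding a measure of mass $o(1)$ makes it a coupling on $B$, and these couplings tend to the diagonal. Now apply Theorem \ref{t.ioana}.
\end{proof}

\begin{corollary}\label{c.bits}
In Lemma \ref{l.stable}, suppose that $V=V_0\times X$, where $X$ is a countable product of finite probability spaces. Suppose that $\lambda_t$ keeps the $V_0$-coordinate and resamples each coordinate of $X$ with probability $t$. Then $q$ is piecewise a function of the $V_0$-coordinate.
\end{corollary}

\begin{proof}
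By Lemmas \ref{l.stable} and \ref{l.junta}, $q$ is piecewise a function of the coordinate in $V_0\times\Omega$. It is also piecewise a function of the coordinate in $V_0\times X$. Apply \eqref{eq.meet}.
\end{proof}

\section{Actions of non-amenable groups}

In this section we prove Theorem \ref{t.nonamenable}. Let $\Gamma$ be non-amenable. From now on $\Gamma\actson(X,\mu)$ is the Bernoulli shift on $(\{0,1\}^\N)^\Gamma$ with the uniform measure.

\subsection{A free subrelation}
We refine the theorem of Gaboriau and Lyons \cite{galy}. Property (b) below is analogous to a theorem of Tim\'ar \cite{timar} on neighbouring percolation clusters.

\begin{lemma}\label{l.free}
There are a non-null set $U\subseteq X$, a finite $n\geq3$, and a free measure preserving action $(g,x)\mapsto g\cdot x$ of $F=\F_n$ on $U$ with $F\cdot x\subseteq\Gamma x$, such that:
\begin{enumerate}[\rm(a)]
\item the first generator $a$ of $F$ is weakly mixing on $U$;
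\item if $C$ and $C'$ are distinct $F$-orbits and $\gamma\in\Gamma$, then $C\cap\gamma^{-1}C'$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $X=X_1\times(\{0,1\}^2)^\Gamma$, where $X_1\cong[0,1]^\Gamma$. By \cite{galy} there is a free action of $\F_2=\langle s_1,s_2\rangle$ on $X_1$ whose orbits lie in $\Gamma$-orbits. Lift it to $X$. Its orbits are $4$-regular trees, with metric $d$. Retain the edge $\{x,s_ix\}$ if the $i$th of the two additional bits of $x$ at $1\in\Gamma$ equals $1$. Given the $X_1$-coordinate, the edges in a $\Gamma$-orbit are retained independently with probability $1/2$. Let $\mathcal C$ be the equivalence relation whose classes are the resulting clusters.

Fix $\gamma\in\Gamma$, and count the points $y$ such that $x\mathrel{\mathcal C}y$ and $\gamma x\mathrel{\mathcal C}\gamma y$, on the event that $x$ and $\gamma x$ lie in different clusters. For such $y$, the geodesics from $x$ to $y$ and from $\gamma x$ to $\gamma y$ are disjoint and retained. By the Cauchy--Schwarz inequality, the conditional expectation of the count is at most
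$$
\sum_y2^{-d(x,y)}2^{-d(\gamma x,\gamma y)}\leq\sum_{w\in\F_2}4^{-|w|}<\infty.
$$
Thus (b) holds for the classes of $\mathcal C$.

We now use the basic facts on cost from \cite{gaboriau00}. The retained edges form a treeing of cost $1$, so $\mathcal C$ has cost $1$. The isolated points have positive measure, and a hyperfinite relation with this property has cost less than $1$. So $\mathcal C$ is not hyperfinite. By Chifan and Ioana \cite[Theorem 1]{ci}, any subrelation of the Bernoulli orbit relation admits a partition into invariant sets consisting of one hyperfinite piece and countably many ergodic non-hyperfinite pieces. Let $U_0$ be a non-null piece of the latter kind.

The relation $\mathcal C|U_0$ is treeable and not hyperfinite, so its normalized cost $c$ satisfies $1<c<\infty$. For $U\subseteq U_0$, the relation $\mathcal C|U$ is treeable with normalized cost $1+(c-1)\mu(U_0)/\mu(U)$. Choose $U$ so that this is an integer $n\geq3$.

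An ergodic treeable p.m.p. relation of cost $n$ is generated by a free action of $\F_n$ in which each generator is ergodic. This is Hjorth's lemma on cost attained, as strengthened by Miller and Tserunyan \cite{mt}. Apply it to $\mathcal C|U$. By Dye's theorem, we can replace the first generator by a weakly mixing transformation with the same orbits. The action remains free and has the same orbits.
\end{proof}

\subsection{The actions $\sigma_\alpha$}
Fix $F\actson U$ as in Lemma \ref{l.free}, and $F\actson B$ as in Theorem \ref{t.gaboriau}. Write $F=\langle a\rangle*F'$. Choose $\Lambda_1\leq F'$ of infinite rank, and let $\Lambda=\langle a\rangle*\Lambda_1$. Normal forms show that if $ga^kg^{-1}\in\Lambda$ with $k\neq0$, then $g\in\Lambda$. Hence every $\langle a\rangle$-orbit in $\Lambda\backslash F$ other than $\{\Lambda\}$ is infinite. Since $\Lambda\neq F$, the index of $\Lambda$ is infinite.

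Fix an epimorphism $\Lambda\to H$ with $a$ in its kernel. Given $\alpha\in A(H)$, let $\Lambda$ act on $Y$ through $\alpha$. We use co-induction along a subrelation, as introduced by Epstein \cite{epstein}. Let $Z$ be the space of quadruples $(x,\beta,\eta,\epsilon)$, where $x\in X$ and
\begin{itemize}
\item $\beta:\Gamma x\cap U\to B$ is $F$-equivariant;
\item $\eta:\Gamma x\cap U\to Y$ is $\Lambda$-equivariant;
\item $\epsilon:\Gamma x\to\{\pm1\}$ is arbitrary.
\end{itemize}
Define $\sigma_\alpha$ by $\gamma(x,\beta,\eta,\epsilon)=(\gamma x,\beta,\eta,\epsilon)$.

By ergodicity, the number of $F$-orbits in $\Gamma x\cap U$ is almost surely constant. Enumerate representatives of the $F$-orbits and of the $\Lambda$-orbits by Borel functions of $x$, starting with $x$ itself when $x\in U$. Evaluating $\beta$ and $\eta$ at these representatives, and $\epsilon$ at the points $\gamma x$, gives an identification
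\begin{equation}\label{eq.Z}
Z=X\times\prod_{i\in I}W_i,\qquad W_i\in\{B,Y,\{\pm1\}\}.
\end{equation}
Give $Z$ the product measure. It does not depend on the representatives, so it is $\Gamma$-invariant. In these coordinates, $\gamma$ permutes $I$ and applies elements of $F$ and $\Lambda$ which depend only on $\gamma$ and $x$. It follows that $\alpha\mapsto\sigma_\alpha$ is continuous. A conjugacy from $\alpha$ to $\alpha'$, applied to the values of $\eta$, conjugates $\sigma_\alpha$ to $\sigma_{\alpha'}$.

Let $Z_U$ be the part of $Z$ over $U$. The group $F$ acts freely on $Z_U$ by moving $x$, and $b(x,\beta,\eta,\epsilon)=\beta(x)$ is a factor map $Z_U\to B$. Part (iii) of the next lemma follows \cite{et} in reading the invariant from the ergodic components of a subgroup.

\begin{lemma}\label{l.basic}
\begin{enumerate}[\rm(i)]
\item The action $\sigma_\alpha$ is free and weakly mixing.
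\item $F$ acts ergodically on the fibered product $Z_U\times_BZ_U$, and so on $Z_U$.
\item The conjugacy class of $F\actson Z_U$ determines that of $\alpha$.
\item The map $b$ is injective on $\Gamma z\cap Z_U$ for almost every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
As an $F$-space, $Z_U=B\times W\times\tilde U$. Here $W\cong Y^{\Lambda\backslash F}$ is the co-induced action, which records $(\eta(g\cdot x))_{g\in F}$. The factor $\tilde U$ records $x$, $\epsilon$, and the values of $\beta$ and $\eta$ outside $F\cdot x$. Since $\Lambda$ has infinite index, $F\actson W$ is weakly mixing.

We claim that $a$ is weakly mixing on $\tilde U$. Let $f_1$ and $f_2$ be bounded functions on $\tilde U$ depending only on $x$ and the labels at the points of $Kx$, with $K\subseteq\Gamma$ finite. Given $x$, the functions $f_1$ and $f_2\circ g$ are independent, unless for some $\gamma,\delta\in K$ the points $\gamma x$ and $\delta(g\cdot x)$ coincide or lie in a common $F$-orbit other than $F\cdot x$. By Lemma \ref{l.free}(b), this happens for only finitely many $g\in F$. So
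$$
\int f_1\cdot(f_2\circ g)-\int\E(f_1|x)\cdot(\E(f_2|x)\circ g)\longrightarrow0\quad\text{as }g\to\infty.
$$
The claim now follows from Lemma \ref{l.free}(a).

This gives (ii), since $Z_U\times_BZ_U=B\times(W\times\tilde U)^2$. The same argument, with all labels doubled, shows that $F$ is ergodic on the part of $Z\times_XZ$ over $U$. Hence $\Gamma$ is ergodic on $Z\times_XZ$. So $Z$ is a relatively weakly mixing extension of the free weakly mixing action on $X$, which proves (i).

The element $a$ acts trivially on the coordinate $\eta(x)\in Y$ of $W$, and as a Bernoulli shift on the other coordinates of $W$. It is weakly mixing on $B\times\tilde U$. So the $a$-invariant $\sigma$-algebra of $Z_U$ is generated by $\eta(x)$. The group $\Lambda$ acts on it through $\alpha$, which proves (iii).

Finally, $\beta$ is injective on each $F$-orbit because $F\actson B$ is free. Its values on different $F$-orbits are independent and have non-atomic distribution. This proves (iv).
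\end{proof}

Below, primes indicate the objects built from a second action $\alpha'$.

\subsection{From von Neumann equivalence to orbit equivalence}
We use Popa's intertwining relation $\prec$ \cite[\S2]{popa06b}. For von Neumann subalgebras $Q,A$ of a separable ${\rm II}_1$ factor, $Q\not\prec A$ means that there are unitaries $u_k\in Q$ with $\|E_A(yu_ky')\|_2\to0$ for all $y,y'$ in the factor. If $Q\prec A$, then the relative commutants satisfy the reverse relation \cite[Lemma 3.5]{vaes}. Cartan subalgebras related by $\prec$ are unitarily conjugate \cite[Theorem A.1]{popa06a}. The passage of uniform convergence to normalizers in the next proof follows Peterson \cite{peterson}.

\begin{lemma}\label{l.cartan}
If $\sigma_\alpha$ and $\sigma_{\alpha'}$ are stably von Neumann equivalent, then they are stably orbit equivalent.
\end{lemma}

\begin{proof}
Let $A=L^\infty(Z)$ and $M=A\rtimes\Gamma$. After exchanging $\alpha$ and $\alpha'$ if necessary, we can identify the corner of $L^\infty(Z')\rtimes\Gamma$ given by $Z'_U$ with $pMp$, for a non-zero projection $p\in L^\infty(X)\subseteq A$. Then $A_1=L^\infty(Z'_U)$ is a Cartan subalgebra of $pMp$. Let $Q\subseteq A_1$ be the algebra of functions of $b'$. It is rigid in $pMp$, since $pMp$ contains $L^\infty(B)\rtimes F$. By Lemma \ref{l.basic}(iv), its relative commutant is $A_1$.

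If $Q\prec Ap$ in $pMp$, then $Ap\prec A_1$. So these Cartan subalgebras are conjugate, and this gives a stable orbit equivalence. Suppose instead that $Q\not\prec Ap$. Then there are unitaries $u_k\in Q$ each of whose Fourier coefficients over $A$ tends to $0$ in $\|\cdot\|_2$. We derive a contradiction.

We have $Z=Z_1\times\{\pm1\}^\Gamma$, where the Bernoulli factor records $\epsilon$. Let $M_t\supseteq M$ be the crossed product of $Z\times\{\pm1\}^\Gamma$, where the new coordinates $\tilde\epsilon$ are independent and equal $-1$ with probability $t/2$. The factor map $(z_1,\epsilon,\tilde\epsilon)\mapsto(z_1,\epsilon\tilde\epsilon)$ gives a second trace preserving embedding $\iota_t:M\to M_t$, with $\iota_t(p)=p$.

Let $P_t=E_M\circ\iota_t$. For finite $S\subseteq\Gamma$, let $\chi_S$ be the product of the coordinates of $\epsilon$ in $S$. On $\chi_S(L^\infty(Z_1)\rtimes\Gamma)$, the map $P_t$ is multiplication by $(1-t)^{|S|}$. So $0\leq P_t\leq1$ on $L^2(M)$, and $P_t\to{\rm id}$ pointwise. With $\delta_t=\iota_t-P_t$, it follows that
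\begin{equation}\label{eq.trans}
\|\iota_t(y)-y\|_2^2=2\langle(1-P_t)y,y\rangle\leq2\langle(1-P_t^2)y,y\rangle=2\|\delta_t(y)\|_2^2.
\end{equation}
For a set $\mathcal G$ of unitaries of $pMp$, put $e_t(\mathcal G)=\sup_{u\in\mathcal G}\|\iota_t(u)-u\|_2$. By rigidity, $e_t(\mathcal U(Q))\to0$.

Next, for any bounded sequence $w_k\in M$ we have
\begin{equation}\label{eq.mixing}
\langle u_k\xi w_k,\xi'\rangle\to0\quad\text{for all }\xi,\xi'\in L^2(M_t)\ominus L^2(M).
\end{equation}
Indeed, we may assume that $\xi=fy$ and $\xi'=f'y'$, where $y,y'\in M$ and $f,f'$ are mean zero functions of finitely many coordinates of $\tilde\epsilon$. Then $E_M(\overline{f'}u_kf)$ involves only a fixed finite set of Fourier coefficients of $u_k$, so it tends to $0$ in $\|\cdot\|_2$.

Let $v$ be a unitary of $pMp$, and put $w_k=v^*u_k^*v$. Suppose that $\iota_t$ moves every $u_k$ and $w_k$ by at most $e$. From $u_kvw_k=v$ we get $\|u_k\iota_t(v)w_k-\iota_t(v)\|_2\leq2e$. Projecting onto $L^2(M_t)\ominus L^2(M)$ gives $\|u_k\delta_t(v)w_k-\delta_t(v)\|_2\leq2e$. By \eqref{eq.mixing}, $2\|\delta_t(v)\|_2^2\leq4e^2$. So $\|\iota_t(v)-v\|_2\leq2e$ by \eqref{eq.trans}.

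Apply this first to $v\in\mathcal U(A_1)$, and then to $v$ in the normalizer $\mathcal N$ of $A_1$. We obtain
$$
e_t(\mathcal N)\leq2e_t(\mathcal U(A_1))\leq4e_t(\mathcal U(Q))\to0.
$$
Let $\zeta$ be the element of least $\|\cdot\|_2$ in the closed convex hull of $\{v\iota_t(v)^*:v\in\mathcal N\}$. Then $\|\zeta-p\|_2\leq e_t(\mathcal N)$. Moreover, $y\zeta=\zeta\iota_t(y)$ for all $y\in\mathcal N$, and hence for all $y\in pMp$. So $e_t(\mathcal U(pMp))\leq2e_t(\mathcal N)\to0$. This is impossible, because
$$
\|\iota_t(p\chi_S)-p\chi_S\|_2^2=2\|p\|_2^2\big(1-(1-t)^{|S|}\big),
$$
and $|S|$ can be arbitrarily large.
\end{proof}

\subsection{From orbit equivalence to conjugacy}

\begin{lemma}\label{l.oe}
If $\sigma_\alpha$ and $\sigma_{\alpha'}$ are stably orbit equivalent, then $F\actson Z_U$ and $F\actson Z'_U$ are conjugate.
\end{lemma}

\begin{proof}
The two orbit relations and the stable orbit equivalence generate an ergodic equivalence relation $\mathcal R$ on $Z\sqcup Z'$. Each class consists of one orbit in $Z$ and one in $Z'$. After rescaling the measure on $Z'$, the relation $\mathcal R$ is measure preserving. Whenever we discard a null set, we discard its $\mathcal R$-saturation.

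We use the following standard fact. If $T_1$ and $T_2$ are non-null sets for an ergodic equivalence relation preserving a finite measure, then for some $l$ there is a measure preserving injection $T_1\to T_2\times[l]$ whose first component sends each point to an equivalent point. Here $[l]=\{1,\dots,l\}$ carries counting measure, which we normalize when applying \S6.

\medskip
\noindent\emph{Step 1: Essential coordinates.}
Using $\mathcal R$, identify $Z'_U$ with a set $T\subseteq Z\times[l]$, and let $q=b':T\to B$. Resampling the coordinates $i\in I$ in \eqref{eq.Z} gives $\Gamma$-invariant couplings on $Z$. Lemma \ref{l.stable} applies with $V=Z$, $G=\Gamma$ and $\Omega=[l]$. Therefore Lemma \ref{l.junta} applies, with base $X\times[l]$.

The sign coordinates are never essential. Every other coordinate at $z$ corresponds to an $F$-orbit or a $\Lambda$-orbit in $\Gamma z\cap Z_U$. So we regard $J$ as assigning to each point of $T$ a finite set of such orbits.

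This set is constant on each $F$-orbit of $T$. Indeed, fix $g\in F$ and $i\in I$. Partition $T$ into countably many sets $C$ on which $g$ acts by $(z,k)\mapsto(\gamma z,k')$ with $\gamma,k,k'$ fixed, and on which coordinate $i$ at $z$ corresponds to the same orbit as a fixed coordinate $i'$ at $\gamma z$. On $C$, the point $z$ with coordinate $i$ forgotten and the point $\gamma z$ with coordinate $i'$ forgotten determine each other. Since $q$ is equivariant, $g$ maps $C\cap D_{\{i\}}$ onto $(g\cdot C)\cap D_{\{i'\}}$. We may therefore write $J(C')$ for an $F$-orbit $C'\subseteq Z'_U$.

The set $J(C')$ is non-empty. Otherwise, by ergodicity, it is almost always empty, and $q$ is piecewise a function of $x\in X$. Corollary \ref{c.bits}, with $V=X$, $G=\Gamma$ and $\Omega=\prod_iW_i\times[l]$, then shows that $q$ is piecewise constant. But $B$ is non-atomic.

\medskip
\noindent\emph{Step 2: Matching the $F$-orbits.}
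One cannot assign, in a Borel way, a non-empty finite subset of its $\mathcal R$-class to each $F$-orbit in a non-null set. Indeed, list Borel bijections whose graphs cover $\mathcal R$, and apply the first one which makes the finite set meet the $F$-orbit. This selects a non-empty finite subset of the orbit, contradicting Poincar\'e recurrence.

On the other hand, two distinct $F$-orbits $C_1,C_2$ in one $\Gamma$-orbit determine a non-empty finite set. By Lemma \ref{l.free}(b), we can take $C_1\cap\gamma^{-1}C_2$ for the first $\gamma$ for which it is non-empty. Taking the union over ordered pairs, the same holds for any finite collection of at least two such orbits.

It follows that all members of $J(C')$ lie in a single $F$-orbit $j(C')\subseteq Z_U$. By symmetry we obtain a map $j'$ from the $F$-orbits in $Z_U$ to those in $Z'_U$. The same reasoning, applied to the pair $C',j'(j(C'))$, shows that $j'\circ j$ is the identity. Likewise $j\circ j'$ is the identity.

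Suppose that $J(C')$ contains a $\Lambda$-orbit on a non-null set, and hence almost everywhere. Then
$$
z\mapsto\{\Lambda g:\Lambda g\cdot z\in J(j'(F\cdot z))\}
$$
is an equivariant map from $Z_U$ to the non-empty finite subsets of $\Lambda\backslash F$. Averaging the uniform measures on these subsets gives an invariant probability measure on an infinite transitive $F$-set, which is impossible. Hence $J(C')=\{j(C')\}$.

By Lemma \ref{l.junta}, $b'$ is piecewise a function of $x$ and of the value of $\beta$ at the representative of $j(C')$. Let $\varphi:Z'_U\to Z_U$ be any Borel map with $\varphi(z')\in j(F\cdot z')$. Piecewise, $\varphi(z')$ differs from the $Z$-component of $z'\in T$ by a fixed element of $\Gamma$, and from that representative by a fixed element of $F$. Therefore $b'$ is piecewise a function of $(b,x)\circ\varphi$.

\medskip
\noindent\emph{Step 3: Removing the dependence on $x$.}
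The sets $C'\cup j(C')$ are the classes of an ergodic subrelation $\mathcal S$ of $\mathcal R$ on $Z_U\sqcup Z'_U$. Using $\mathcal S$, identify $Z'_U$ anew with a set $T\subseteq Z_U\times[l]$. By \eqref{eq.Z} we can write $Z\times[l]=(B\times X)\times\Omega$, where the displayed $B$-coordinate equals $b$ over $U$.

Let $G=F\times\Gamma$ act on $V=B\times X$ coordinatewise. Resampling the bits of $X$ gives $G$-invariant couplings. Hypothesis (a) of Lemma \ref{l.stable} holds by the definition of $\mathcal S$, and (c) holds by Step 2. Corollary \ref{c.bits} shows that $b'$ is piecewise a function of $b\circ\varphi$, where $\varphi:T\to Z_U$ is the projection. Since $b$ is equivariant, this remains true for every Borel map $\varphi:Z'_U\to Z_U$ with graph in $\mathcal S$. The symmetric statement holds as well.

Consequently, there are non-null sets $C\subseteq Z_U$ and $C'\subseteq Z'_U$, a Borel bijection $\psi:C\to C'$ with graph in $\mathcal S$, and Borel maps $f,f':B\to B$ such that
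$$
b'\circ\psi=f\circ b\quad\text{and}\quad b=f'\circ b'\circ\psi\quad\text{on }C.
$$
Let $B_0$ be the set of points of $B$ over which $C$ has positive fiber measure, and define $B_1$ in the same way from $C'$. Then $f:B_0\to B_1$ is a non-singular isomorphism with inverse $f'$.

\medskip
\noindent\emph{Step 4: The map $f$ is inner.}
For $z\in Z_U$, put $r(z)=b'(\psi(h\cdot z))$, where $h$ is the first element of $F$ with $h\cdot z\in C$. The orbit $Fr(z)$ depends only on $F\cdot z$, and it equals $Ff(b(z))$ for $z\in C$. So the set
$$
\{(z_1,z_2)\in Z_U\times_BZ_U:Fr(z_1)=Fr(z_2)\}
$$
is invariant and contains the non-null set $C\times_BC$. By Lemma \ref{l.basic}(ii), it is conull.

Let $g\in F$, and let $u$ be a typical point with $u,gu\in B_0$. Both $C$ and $g\cdot C$ have positive measure in the fiber over $gu$. Choosing a typical point from each gives $Ff(gu)=Ff(u)$. The same argument applies to $f'$. Thus $f$ is an isomorphism between the restrictions to $B_0$ and $B_1$ of the orbit relation of $F\actson B$. By ergodicity, it preserves the normalized measures.

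These restrictions have normalized costs $1+(n-1)/\mu_B(B_i)$, so $\mu_B(B_0)=\mu_B(B_1)$. Therefore $f$ extends to an automorphism of the orbit relation. This automorphism is inner by the choice of $B$.

Shrinking $C$, we may now assume that $b'\circ\psi=h\circ b$ for a fixed $h\in F$. Replacing $\psi$ by $h^{-1}\circ\psi$, we may assume that $b'\circ\psi=b$. If $z$ and $g\cdot z$ lie in $C$, then $\psi(g\cdot z)=g'\cdot\psi(z)$ for some $g'\in F$. Applying $b'$ gives $g'=g$, since $F\actson B$ is free. Hence $g\cdot z\mapsto g\cdot\psi(z)$ is a well-defined, equivariant, non-singular bijection $F\cdot C\to F\cdot\psi(C)$. By ergodicity, its domain and range are conull and it preserves the normalized measures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.nonamenable}]
The map $\alpha\mapsto\sigma_\alpha$ is continuous and preserves conjugacy. By Lemma \ref{l.basic}(i), it takes values in $\actfwm(\Gamma)$. The remaining assertion follows from Lemmas \ref{l.cartan}, \ref{l.oe} and \ref{l.basic}(iii).
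\end{proof}

\section{Conjugacy, orbit equivalence and von Neumann equivalence are maximal}

Conjugacy is induced by a Polish group action. Together with (B3), this shows that all relations in Theorems \ref{t.intro1}--\ref{t.intro3} reduce to $\Emax$ and are analytic. Isomorphism of countable graphs is complete analytic \cite{fs} and reduces to $\Emax$, and completeness of an analytic set can be witnessed by Borel maps \cite{kechris97}. So it only remains to reduce $\Emax$ to each relation. Fix $H$ and $e\mapsto\alpha_e$ as in Theorem \ref{t.family}.

\subsection{Measure preserving actions}

\begin{proof}[Proof of Theorems \ref{t.intro1} and \ref{t.intro2}]
Suppose $\Gamma$ is infinite and amenable. By Theorems \ref{t.family} and \ref{t.amenable}, the map $e\mapsto\sigma_{\alpha_e}$ reduces $\Emax$ to conjugacy of free mixing actions of $\Gamma$.

If $\Gamma$ is non-amenable, use Theorem \ref{t.nonamenable} instead. Equivalent points then give conjugate actions, while inequivalent points give actions which are not even stably von Neumann equivalent. So one map reduces $\Emax$ simultaneously to conjugacy, orbit equivalence and von Neumann equivalence on $\actfwm(\Gamma)$.
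\end{proof}

\subsection{Isomorphism of factors}

\begin{proof}[Proof of Theorem \ref{t.intro3}]
Take $\Gamma=\SL_3(\Z)$, and let $M_e$ be the group measure space factor of $\sigma_{\alpha_e}$. By the preceding proof, the maps $e\mapsto M_e$ and $e\mapsto M_e\ot\mathcal B(\ell^2)$ give the reductions for types ${\rm II}_1$ and ${\rm II}_\infty$.

For type ${\rm III}_\lambda$ we follow \cite{st} and use $e\mapsto M_e\ot N$, where $N$ is a fixed injective factor of that type. Suppose $M_e\ot N\cong M_{e'}\ot N$. The continuous core of $M_e\ot N$ is the tensor product of $M_e$ with the core of $N$. By \cite{connes}, the latter is a direct integral of copies of $R\ot\mathcal B(\ell^2)$, where $R$ is the hyperfinite ${\rm II}_1$ factor. Uniqueness of the central decomposition shows that $M_e\ot R$ and $M_{e'}\ot R$ are stably isomorphic. They are then isomorphic, since all amplifications of $R$ are isomorphic.

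The factors $M_e$ are full, since $\Gamma$ has property (T) and $L\Gamma$ has trivial relative commutant in $M_e$. By Popa's theorem \cite[Theorem 5.1]{popa07}, full ${\rm II}_1$ factors which become isomorphic after tensoring with $R$ are stably isomorphic. Hence $e\mathrel{\Emax}e'$.
\end{proof}

The actions constructed in \S7 are not mixing, since $\alpha$ is stored in the invariant sets of an infinite subgroup of $F$. Our argument therefore leaves the following open.

\begin{problem}
Do Theorems \ref{t.intro1} and \ref{t.intro2} hold for the free mixing actions of every non-amenable group?
\end{problem}

\end{document}
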